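\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amssymb,amsmath}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathbb F}_2}
\newcommand{\HH}{{\bf H}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\begin{document}

\begin{center}
\large\bf Non-ruledness of singular Fano hypersurfaces\\ of arbitrary index
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
A complex Fano hypersurface of degree $d\geqslant 5$ with ordinary multiple points is shown to be ruled only if one of these points has multiplicity at least $d-1$. The same holds for quartics of dimension at least five. For arbitrary singularities we give a criterion of non-ruledness in terms of a log canonical threshold. There is no restriction on the Fano index, and no assumption of generality or factoriality. In particular, no smooth hypersurface of degree at least four is rational. The proof combines a homological form of the circle method with Smith theory for the involution $t\mapsto -t$ of the projective line.

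Bibliography: 25 titles.
\end{quote}

\noindent 14E08, 14J45, 14J70

\section*{Introduction}

{\bf 0.1. Statement of the main results.} Let $X=\{F=0\}\subset\PP^{n+1}$ be a complex hypersurface of degree $d$, where $4\leqslant d\leqslant n+1$. Put
$$
N=n+2,\qquad \iota=N-d,\qquad \beta=\frac{n+1}{d-1}=1+\frac{\iota}{d-1},
$$
so that $\iota$ is the Fano index. A variety is {\it ruled} if it is birational to a product $T\times\PP^1$. Rational varieties are ruled. Projection from a point of multiplicity $d-1$ shows that a hypersurface with such a point is rational, and a point of multiplicity $d$ makes it a cone. We prove that for ordinary singularities these are the only ruled examples. Here a singular point is {\it ordinary} if its projectivized tangent cone is smooth.

{\bf Theorem 1.} {\it Assume that all singular points of $X$ are ordinary. If $d=4$ and $X$ is singular, assume also that $n\geqslant 5$. Then $X$ is ruled if and only if it has a point of multiplicity at least $d-1$.}

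Thus, unless it is a cone, such an $X$ is rational precisely when it has a point of multiplicity $d-1$. Some restriction on singular quartics is needed, since there are rational nodal quartic threefolds. Nodal quartic fourfolds are the one case that we leave undecided. The statement fails for $d=3$, since there are smooth rational cubics in every even dimension.

For arbitrary singularities we use two invariants. Let $c$ be the codimension of $\{\nabla F=0\}$ in $\C^N$. Let $\gamma$ be the log canonical threshold on $\C^N\setminus\{0\}$ of the ideal
$$
(F)+(\partial_1F,\dots,\partial_NF)^2,
$$
an invariant studied in \cite{CKM}. For smooth $X$ we have $c=N$ and $\gamma=\infty$.

{\bf Theorem 2.} {\it The hypersurface $X$ is not ruled if}
$$
c\geqslant 2\beta+2\quad\mbox{and}\quad \gamma\geqslant\beta+\frac{\beta+1}{\lfloor (c-1)/\beta\rfloor}.
$$

The conditions involve $n$ and $d$ only through $\beta$. So when $n/d$ is bounded, they allow singular loci of bounded codimension.

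{\bf Corollary 1.} {\it {\rm (i)} A smooth complex hypersurface of degree at least $4$, of any positive dimension, is not ruled.

{\rm (ii)} If $\gamma\geqslant(3\beta+1)/2$, then $X$ is not ruled. This applies when all singular points of $X$ are quadratic of rank at least $3\beta+1$.

{\rm (iii)} In the space of forms of degree $d$, the ruled hypersurfaces lie in a Zariski closed subset of codimension at least $\binom{n+2-\lceil3\beta\rceil}{2}+1$.}

{\bf Proof of the corollary.} In the Fano range (i) is a case of Theorem 1. Outside that range the geometric genus is positive.

For (ii) we may assume that $X$ is singular. The ideal defining $\gamma$ has multiplicity at least $2$ along $\{\nabla F=0\}$, so $c\geqslant2\gamma\geqslant3\beta+1\geqslant 2\beta+2$. Then $\lfloor(c-1)/\beta\rfloor\geqslant2$ and Theorem 2 applies. At a quadratic point of rank $k$ there are $k$ partial derivatives with independent differentials, so the local threshold is at least $k/2$.

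Finally, having a singularity of rank $\leqslant k$ at a prescribed point of $\PP^{n+1}$ is a condition of codimension $n+2+\binom{n+2-k}{2}$. Take $k=\lceil3\beta\rceil$ and let the point move to get (iii). Q.E.D.\vspace{0.2cm}

{\bf 0.2. The regularity conditions.} All topological spaces in this paper are semi-algebraic and locally compact. We write $H_j$ for Borel--Moore homology with coefficients in $\FF$, and $\tp Y$ for the largest $j$ with $H_j(Y)\neq0$ (or $-\infty$ if there is none). Besides the exact sequence of a closed subset, we use two elementary facts.

(H1) If all fibres of a map $Y\to Y'$ have $\tp\leqslant j$, then $\tp Y\leqslant j+\dim_{\mathbb R}Y'$.

(H2) The product of any space with a half-open interval has zero homology. An example is the set $\{\re f\leqslant0\}$, where $f$ is a non-constant affine function on $\C^k$.

For a jet $y\in(\C[\tau]/\tau^a)^N$ and $j<a$, let $F_j(y)$ be the coefficient of $\tau^j$ in $F(y)$. For $a\geqslant1$ put
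$$
J_a=\{y\in(\C[\tau]/\tau^a)^N\ |\ y(0)\neq0,\ \re F_{a-1}(y)\leqslant0\}.
$$
We call $X$ {\it regular} if $F$ is irreducible and for every $a\geqslant 1$
$$
\tp J_a\leqslant2(aN-a\beta-1).\eqno{({\rm R}_a)}
$$
The homology of $J_a$ is the topological counterpart of a complete exponential sum of $F$ modulo $\tau^a$, and $({\rm R}_a)$ asks for a definite amount of cancellation in that sum. Theorems 1 and 2 reduce to the next two statements.

{\bf Theorem 3.} {\it A regular hypersurface is not ruled.}

{\bf Theorem 4.} {\it The hypersurface $X$ is regular in each of the following cases:

{\rm (i)} the inequalities of Theorem 2 hold;

{\rm (ii)} $X$ is as in Theorem 1 and all multiplicities are at most $d-2$.}\vspace{0.2cm}

{\bf 0.3. The structure of the paper.} Sections 1--3 contain the proof of Theorem 3. Section 4 contains the proof of Theorem 4 and can be read separately.

We work with $N$-tuples $x(t)$ of binary forms of large degree, on which the equation $F(x)=0$ is imposed only along divisors of bounded degree. In Section 1 a ruling of $X$ produces a rational equivalence between a distinguished cycle of such tuples and a cycle that avoids finitely many test points.

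In Section 2 we introduce Lagrange multipliers for the equation $F(x)=0$ and prove a vanishing theorem for the resulting spaces. This is the only place where the conditions $({\rm R}_a)$ are used.

In Section 3 the vanishing theorem makes the relation of Section 1 equivariant for $t\mapsto-t$. Passing to fixed points gives a similar relation in half the degree. After finitely many such steps one side of the relation vanishes for reasons of dimension, while the other does not.\vspace{0.2cm}

{\bf 0.4. Historical remarks.} The main source of irrationality theorems for {\it all} members of a family of higher-dimensional Fano varieties has been birational rigidity. For smooth hypersurfaces of index one see \cite{IM,P98,dF}. For singular ones see \cite{LZ} and \cite{P02}; the latter allows points of multiplicity up to $d-2$ under conditions of general position. General hypersurfaces of index two and large dimension are treated in \cite{P16}.

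Our starting point is the paper of Eckl and Pukhlikov \cite{EP} on double hypersurfaces of index one. There, explicit local conditions imply superrigidity and give a quadratic bound for the codimension of the remaining locus. We keep that format, with non-ruledness as the conclusion, and remove the restriction on the index.

For large index the known results concern {\it very general} hypersurfaces. Koll\'ar \cite{Ko} proved their non-ruledness for $d\geqslant2\lceil(n+3)/3\rceil$, and Fiammengo \cite{Fi} for $d\geqslant2\lceil(n+2)/3\rceil$. After the work of Totaro \cite{To} and Schreieder \cite{Sc}, their stable irrationality was established for $d\geqslant5$ by Hotchkiss \cite{Ho} and for $d=4$ in \cite{BBPZ}. Our method says nothing about stable rationality. The theory of atoms \cite{KKPY,CKK} applies to all smooth members of some families of fourfolds and fivefolds.

Several ideas used below come from elsewhere. The stratification by polar divisors is the ``major arcs'' part of the geometric circle method of Browning and Sawin \cite{BS}; see also \cite{BB}. No minor arcs occur in our argument, which is why $n$ need not be large compared with $d$. The resolution by simplices in Subsection 2.4 is Vassiliev's \cite{Va}. The count of jets in Subsection 1.2 is the one behind the change of variables formula \cite{DL}. Localization for a finite group of rotations of $\PP^1$ is familiar from quantum Steenrod operations and Steenrod uniruledness \cite{Sh,Wi}, although we use no Gromov--Witten theory. Proposition 4.2 is a topological version of the estimate for exponential sums in \cite{CKM}.

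\section{The relation given by a ruling}

We define the cycles that will be used (Subsection 1.1) and then derive a relation between them from a ruling of $X$ (Subsection 1.2). The form $F$ is assumed irreducible.\vspace{0.2cm}

{\bf 1.1. Local cycles.} Let $S_k$ be the space of binary forms of degree $k$, written as polynomials of degree $\leqslant k$ in $t$. Put $V_k=S_k^N$, and let $V_k^\circ$ be the set of tuples with no common zero on $\PP^1$. Every non-zero $x\in V_k$ factors as $x=hy$ with $h\in S_{k-k'}$ and $y\in V^\circ_{k'}$. We call $\dv h$ the {\it base divisor} and $k'=\hgt x$ the {\it height} of $x$. The group $G=\C^*$ acts on all these objects by rescaling $t$.

Suppose we are given integers $e\geqslant1$, $m\geqslant de$ and a non-singular point $\xi$ of the cone $\{F=0\}\subset\C^N$. Choose $\rho=2^r>2m$. Then choose a multiple $E$ of $\rho$ with $E/\rho$ sufficiently large in terms of $m$. Fix $y_*\in V^\circ_{E/\rho}$ whose constant and leading coefficients both equal $\xi$. Let ${\bf P}\subset\PP(V_{E+e})$ be the open set of points of height $\geqslant E$.

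A {\it frame} is a product $B=\prod_i{\rm Sym}^{k_i}\PP^1$, possibly a single point, together with divisors
$$
\sigma_b=m_0[0]+\sum m_iD_i,\qquad b=(D_i)\in B,
$$
of degree $|\sigma|\leqslant m$, where $m_0\geqslant0$ and the other $m_i$ are positive. Put
$$
Z(B)=\{(b,[x])\in B\times{\bf P}\ |\ F(x)\equiv0 \bmod\sigma_b\}.
$$
The {\it test points} of $Z(B)$ are the points $(b,[t^ay_*(t^\rho)])$, where $0\leqslant a\leqslant e$ and $\sigma_b$ is supported on $\{0,\infty\}$.

A {\it local cycle} is an $\FF$-linear combination of irreducible closed $G$-invariant subvarieties $\Phi\subset Z(B)$, for various frames, such that
$$
\dim\Phi=\dim\PP(V_E)+de-|\sigma|.
$$
It is {\it negligible} if none of its components contains a test point.

For $de\leqslant j\leqslant m$ take the one-point frame with $\sigma=j[0]$, and consider the subscheme
$$
\{[t^ey]\ |\ y\in V_E^\circ,\ F(y)\equiv0\bmod t^{j-de}\}\subset{\bf P}.
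$$
Its only test point is $o=[t^ey_*(t^\rho)]$. Since $\nabla F(\xi)\neq0$, it is smooth at $o$, of codimension $j-de$ in $\PP(V_E^\circ)$. Its component through $o$ is a local cycle, which we denote by $Q_j$. In particular, $Q_{de}\cong\PP(V_E^\circ)$.\vspace{0.2cm}

{\bf 1.2. Construction of the relation.}

{\bf Proposition 1.1.} {\it Assume that $X$ is ruled. Then for suitable $e,m,\xi$ there are a frame $B$ and a point $b_0\in B$ with $\sigma_{b_0}=m[0]$, such that $\{b_0\}\times Q_m$ is rationally equivalent on $Z(B)$, modulo $2$, to a negligible cycle.}

{\bf Proof.} Take a birational morphism $g\colon T\times\PP^1\to X$ with $T$ smooth and affine. Let $e$ be the degree of $g^*{\cal O}(1)$ on the fibres, and $v$ the coordinate on them. Choose a non-constant form $f_0$ such that $X^\circ=X\setminus\{f_0=0\}$ is smooth and non-empty, $g$ is an isomorphism over $X^\circ$, and $v$ is a unit on $X^\circ$. After shrinking $T$ and changing $f_0$ accordingly, we may assume the following.

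\begin{itemize}
\item The complement of $g^{-1}(X^\circ)$ is a disjoint union of prime divisors $\Theta_0=\{v=0\}$, $\Theta_1=\{v=\infty\}$, $\Theta_2,\dots$, and $\Theta_i$ is \'etale over $T$ of degree $k_i$.
\item The ideal $(\partial_1F,\dots,\partial_NF)$ pulls back to the ideal of a divisor $\sum j_i\Theta_i$.
\item There are units $\varphi_1,\dots,\varphi_{n-1}$ on $T$ with independent differentials at a point $s_0\in T$.
\end{itemize}

For $i\geqslant2$ let $\psi_i\in{\cal O}(T)[v]$ be the monic equation of $\Theta_i$. On $T\times\PP^1$ we have
$$
\dv\varphi_j=0,\qquad\dv v=\Theta_0-\Theta_1,\qquad\dv\psi_i=\Theta_i-k_i\Theta_1.
$$
Each of these functions is a unit on $X^\circ$, so it is the quotient of a form with no zeros on $X^\circ$ by a power of $f_0$. Let ${\cal F}$ be the finite set consisting of $f_0$ and these numerators. For $f\in{\cal F}$ write $g^*\dv f=\sum\ord_i(f)\Theta_i$. Then
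\begin{equation}\label{deg}
\sum k_i\ord_i(f)=e\deg f.
\end{equation}

Let $\xi$ lie over a point $g(s_0,v_0)\in X^\circ$. Choose $l$ so large that $l\geqslant2j_i$ and $l\geqslant j_i+\ord_i(f)$ for all $i$ and all $f\in{\cal F}$, and that $m=l\sum k_i\geqslant de$. Define the frame by
$$
B=\prod_{i\geqslant1}{\rm Sym}^{k_i}\PP^1,\qquad D_0=[0],\qquad\sigma_b=l\sum_{i\geqslant0}D_i.
$$
Let $b_0$ be the point where all $D_i$ are supported at $0$. Write $D_1=[t_1]$, so that $t_1$ is a rational function on $B$. Let $\Sigma\subset B\times{\bf P}$ be the $G$-invariant closed subscheme given by
\begin{equation}\label{sigma}
F(x)\equiv0\bmod\sigma_b,\qquad f(x)\equiv0\bmod\sum\ord_i(f)D_i\quad(f\in{\cal F}).
\end{equation}
It contains $\{b_0\}\times Q_m$. We write $Q_m$ and $o$ for $\{b_0\}\times Q_m$ and $(b_0,o)$.

{\it Step 1: the only test point on $\Sigma$ is $o$.} At a test point, $f(x)$ has order $a\deg f$ at $0$ and order $(e-a)\deg f$ at $\infty$. Let $k_i'$ be the multiplicity of $0$ in $D_i$. By (\ref{deg}) and (\ref{sigma}),
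$$
\sum k_i'\ord_i(f)=a\deg f\qquad(f\in{\cal F}).
$$
Applied to $v$, this gives $k_1'=k_0'=1$. Applied to $\psi_i$, it gives $k_i'=k_i$. Then $f_0$ gives $a=e$.

{\it Step 2: a tangent vector to $\Sigma$ at $o$ killed by $dt_1$ is tangent to $Q_m$.} Let $\varepsilon^2=0$. Write the vector as
$$
D_i=\{t^{k_i}+\varepsilon\delta_i(t)=0\},\qquad x=t^ey_*(t^\rho)+\varepsilon\sum z_jt^j,
$$
where $\deg\delta_i<k_i$ and $\delta_0=\delta_1=0$. Since $\rho>2m$, we may replace $y_*(t^\rho)$ by $\xi$ in (\ref{sigma}). The first equation becomes
\begin{equation}\label{tan}
\nabla F(\xi)\cdot z_j=0\qquad\mbox{for }j<m-(d-1)e.
\end{equation}
In particular, the coefficients of $z^-=\sum_{j<e}z_jt^{j-e}$ are tangent to the cone at $\xi$. The other equations become
$$
(d\log f)_\xi(z^-)=\sum\ord_i(f)\,\delta_i\,t^{-k_i}\qquad(f\in{\cal F}).
$$
Applied to the $\varphi_j$ and $v$, they show that the coefficients of $z^-$ are proportional to $\xi$. Applied to $\psi_i$, they then give $\delta_i=0$. Finally $f_0$ gives $z^-=0$. Together with (\ref{tan}), these are the equations of $T_oQ_m$.

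{\it Step 3: $\dim_o\Sigma\geqslant\dim Q_m+1$.} The equations (\ref{sigma}) involve $x$ only modulo $\sigma_b$. Near $b_0$ they define a closed subset $\Sigma'$ of the vector bundle over $B$ with fibre $(\C[t]/\sigma_b)^N$. The space $V_{E+e}$ surjects onto each fibre, and the image of $Q_m$ has dimension $(N-1)m-\iota e$. So we must show that $\Sigma'$ has dimension at least $(N-1)m-\iota e+1$ at $(b_0,t^e\xi)$.

For $u\in\C^*$ consider the curve $t\mapsto(s_0,v_0t/(t-u))$. Represent its composite with $g$ by $x_u\in V_e^\circ$ with leading coefficient $\xi$, and let $D_i$ be the pull-back of $\Theta_i$. This is a point of $\Sigma'$ at which $\sum D_i$ is reduced, and it tends to $(b_0,t^e\xi)$ as $u\to0$. It is enough to bound the dimension at these points.

Write $K_{T\times\PP^1}=g^*K_X+\sum a_i\Theta_i$, where $K_X$ is the class of the dualizing sheaf ${\cal O}(-\iota)$. Intersecting with a fibre gives
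$$
\sum k_ia_i=\iota e-2.
$$
Let $\widehat Y$ be the pull-back to $T\times\PP^1$ of the punctured cone over $X$. It comes with a map $\widehat g\colon\widehat Y\to\C^N$ and divisors $\widehat\Theta_i$. On the cone, the wedge product of all the $dx_{k'}$ with $k'\neq k$ equals $\pm\partial_kF$ times a generator of the dualizing sheaf. Hence the maximal minors of $d\widehat g$ generate the ideal of $\sum(a_i+j_i)\widehat\Theta_i$.

Let $\Lambda_i\subset(\C[\tau]/\tau^l)^N$ be the set of jets congruent modulo $\tau^{l-j_i}$ to $\widehat g\circ\alpha$, for some arc $\alpha$ on $\widehat Y$ with $\alpha(0)\in\widehat\Theta_i$. This set is constructible and irreducible. By Taylor's formula and the choice of $l$, its elements satisfy $F\equiv0\bmod\tau^l$ and $f\equiv0\bmod\tau^{\ord_i(f)}$.

Along an arc transversal to $\widehat\Theta_i$, the kernel of $d\widehat g$ modulo $\tau^{l-j_i}$ has dimension at most $a_i+j_i$, by the theory of elementary divisors. The condition on $\alpha(0)$ has codimension one. Therefore
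$$
\dim\Lambda_i\geqslant(N-1)(l-j_i)-1-(a_i+j_i)+Nj_i=(N-1)l-a_i-1.
$$
Now move the points of $\sum_{i\geqslant1}D_i$, and at each point of each $D_i$, $i\geqslant0$, choose an arbitrary jet in $\Lambda_i$. We get an irreducible family in $\Sigma'$ through the given point, of dimension at least
$$
\sum k_i-1+\sum k_i\bigl((N-1)l-a_i-1\bigr)=(N-1)m-\iota e+1.
$$

{\it Step 4.} By Steps 2 and 3, the scheme $\Sigma$ is smooth at $o$ and $t_1$ is a local equation of $Q_m$ on it. Let $\Sigma_o$ be the component of $\Sigma$ through $o$. The function $t_1$ is an eigenfunction of the connected group $G$, so all components of its divisor on $\Sigma_o$ are $G$-invariant. This divisor is $Q_m$ plus components that miss $o$. By Step 1 the latter contain no test point. Q.E.D.

\section{The vanishing theorem}

We construct the spaces in which local cycles will be compared (Subsections 2.1 and 2.2) and bound their homology (Subsections 2.3 and 2.4). In this section $E,e,m,L,K$ are arbitrary non-negative integers with $L\geqslant m\geqslant1$.\vspace{0.2cm}

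{\bf 2.1. Polar parts and their level.} Let ${\cal M}=\omega_{\PP^1}(-dK)$. For an effective divisor $\Delta$ put
$$
\Pol_K(\Delta)=H^0({\cal M}(\Delta)/{\cal M}),
$$
a space of dimension $\deg\Delta$. The elements $P$ of the union $\Pol_K$ of these spaces are called {\it polar parts}. We write $a_t(P)\geqslant0$ for the order of the pole of $P$ at $t\in\PP^1$. For $x\in V_K$ set
$$
W(x,P)=\sum_t{\rm Res}_t\,F(x)P.
$$

The polar parts of total order $\leqslant k$ form a quotient of the vector bundle over ${\rm Sym}^k\PP^1$ with fibres $\Pol_K(\Delta)$. We give them the quotient topology. The equivalence relation is closed and proper. Indeed, it is the union of the images of finitely many bundles with fibre $\Pol_K(\Delta_0)$, over the compact spaces of triples $(\Delta_0,\Delta,\Delta')$ with $\Delta_0\leqslant\Delta,\Delta'$. So the quotient is locally compact and semi-algebraic \cite{Br}, and the quotient map is proper. Increasing $k$ gives closed embeddings. If $P_i\to P$ and the polar divisors of the $P_i$ tend to $\Delta$, then $P\in\Pol_K(\Delta)$.

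Put $\theta=(d-1)/d$, and define the {\it level} of $P$ in two versions:
$$
\ell(P)=\sum_t\lceil\theta a_t\rceil,\qquad
\ell^\circ(P)=\lfloor\theta a_0\rfloor+\lfloor\theta a_\infty\rfloor+\sum_{t\neq0,\infty}\lceil\theta a_t\rceil.
$$
Both are lower semicontinuous, because $\lceil u+u'\rceil\leqslant\lceil u\rceil+\lceil u'\rceil$ and $\lfloor u+u'\rfloor\leqslant\lfloor u\rfloor+\lceil u'\rceil$.

For $x\neq0$ let $\ord_tx$ be the multiplicity of $t$ in the base divisor, and put
$$
\nu_t=a_t(P)-d\ord_tx,\qquad\nu_t^\pm=\max(\pm\nu_t,0).
$$
Give $V_K$ the Hermitian norm in which the monomial vectors are orthonormal. Let $\Omega_K$ be the space of pairs $(x,P)\in V_K\times\Pol_K$ such that
$$
\|x\|=1,\quad E\leqslant\hgt x\leqslant E+e,\quad\ord_0x\geqslant L,\quad\ord_\infty x\geqslant L,
$$
$$
\sum_t\nu_t^+\leqslant m,\qquad\re W(x,P)\leqslant0.
$$
The condition $\hgt x\geqslant E$ is open and the others are closed. Define open subsets $U_K^\circ\subset U_K\subset\Omega_K$ by
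$$
U_K=\{\ell(P)\geqslant(d-1)(K-E)\},\qquad U_K^\circ=\{\ell^\circ(P)\geqslant(d-1)(K-E)\}.
$$
If $\hgt x=E+k$, the inequality defining $U_K$ reads
\begin{equation}\label{level}
\sum_t\lceil\theta\nu_t\rceil\geqslant(d-1)k.
\end{equation}
A term of this sum vanishes exactly when $\nu_t\in\{0,-1\}$. On $U_K$ the negative terms add up to at least $-m$, and so
\begin{equation}\label{cons}
\sum_t\nu_t^+\geqslant(d-1)k,\qquad\nu_0>-dL,\qquad\nu_\infty>-dL.
\end{equation}
In particular, on $U_K$ the polar part $P$ has poles at $0$ and at $\infty$.\vspace{0.2cm}

{\bf 2.2. Stable homology.} Let $A$ be the group of order two acting by the substitution $t\mapsto-t$. We write $H^A_j$ for equivariant Borel--Moore homology. It is a module over $H^*(BA)=\FF[w]$, and there is an exact sequence
\begin{equation}\label{gysin}
H^A_{j+1}(Y)\stackrel{w}{\longrightarrow}H^A_j(Y)\longrightarrow H_j(Y).
\end{equation}
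Moreover, $H_j^A(Y)=0$ for $j>\tp Y$.

Let $q$ be even, and regard $t^q$ as an element of $S_{2q}$. The locus in $U_{K+2q}$ where $\ord_0,\ord_\infty\geqslant L+q$ is closed. By (\ref{cons}), the map
$$
(t^qx,P)\mapsto(x,t^{dq}P)
$$
makes it an equivariant affine bundle of rank $2dq$ over $U_K$, and preserves all the $\nu_t$. The Thom isomorphism followed by push-forward gives a {\it stabilization map} $H_j(U_K)\to H_{j+4dq}(U_{K+2q})$. Put
$$
\lambda(K)=2\bigl(\dim\PP(V_E)+d(K-E)\bigr),\qquad\HH_i(U)=\varinjlim H_{\lambda(K)+i}(U_K).
$$
Define $\HH_i^A$ in the same way. We use this notation for any system of spaces with such stabilization maps. Direct limits are exact, so the usual long exact sequences persist.

The purpose of stabilization is to remove the homology that comes from moving base points.

{\bf Lemma 2.1.} {\it Let ${\cal L}$ be an equivariant complex line bundle on an $A$-space $Y$. Consider the bundles ${\cal L}\otimes S_b$ with the inclusions $t^q\colon S_b\to S_{b+2q}$.

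{\rm (i)} For large $q$, the equivariant Euler class of ${\cal L}\otimes(S_{b+2q}/t^qS_b)$ is zero.

{\rm (ii)} For the sphere bundles ${\mathbb S}_b\to Y$, push-forward gives $\varinjlim H_j({\mathbb S}_b)\cong H_j(Y)$ and $\varinjlim H^A_j({\mathbb S}_b)\cong H^A_j(Y)$.}

{\bf Proof.} The bundle in (i) is the sum of $q$ copies of ${\cal L}\otimes\C[A]$. The latter has a nowhere vanishing invariant section near every orbit. As $Y/A$ is finite-dimensional, finitely many invariant open sets carrying such sections cover $Y$. So the Euler class of ${\cal L}\otimes\C[A]$ is nilpotent, which proves (i).

In the exact sequence of the disc bundle and its boundary ${\mathbb S}_b$, the third term is the homology of the total space of ${\cal L}\otimes S_b$. The transition maps on that term are the Euler classes in (i), so its limit is zero. This proves (ii). Q.E.D.

Let $\Omega_K^\flat\subset\Omega_K$ be the closed subset where $\hgt x=E$ and all $\nu_t\leqslant0$. It is a vector bundle of rank $d(K-E)$ over a sphere bundle over $\PP(V_E^\circ)$. By Lemma 2.1, $\HH_0(\Omega^\flat)=\FF$, and the generator corresponds to the fundamental class of $\PP(V_E^\circ)$. We call its image in $\HH_0(U^\circ)$ the {\it basic class}.

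{\bf Proposition 2.1.} {\it Let $X$ be regular and $E$ sufficiently large in terms of $m$. Then:

{\rm (i)} $\HH_1^A(U)=0$;

{\rm (ii)} the restriction $\HH_0(U)\to\HH_0(U^\circ)$ is injective;

{\rm (iii)} the basic class is non-zero.}\vspace{0.2cm}

{\bf 2.3. The estimate for a fixed polar part.} For $\Pi\in\Pol_k$ put
$$
Y_k(\Pi)=\{y\in V_k^\circ\ |\ \re W(y,\Pi)\leqslant0\}.
$$

{\bf Lemma 2.2.} {\it Let $X$ be regular. Suppose that $\Pi$ has $p$ distinct poles, of total order $s$, and put $C=2(\beta s+p)$. Then}
$$
\tp Y_k(\Pi)\leqslant2\dim V_k-\min(C,k-s).
$$

{\bf Proof.} This is trivial if $s=0$ or $k\leqslant s$. We use induction on $k$. Define $Y'\supset Y_k(\Pi)$ in the same way, but requiring $y$ to be non-zero only at the poles of $\Pi$. Since $k>s$, the jets of $y$ along the polar divisor are independent.

Near a pole of order $a$ write $\Pi=u(\tau)\tau^{-a}d\tau$, where $u$ is a unit. The residue there is $F_{a-1}(u^{1/d}y)$. By the conditions $({\rm R}_a)$ and the K\"unneth formula, the closed subset of $Y'$ on which every residue has real part $\leqslant0$ has $\tp\leqslant2\dim V_k-C$.

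Partition the rest of $Y'$ according to the first pole at which the residue has positive real part. Once the jets at the other poles are fixed, this real part ranges over an interval of the form $(0,u_0]$, possibly empty. Real rescaling of the jet splits off that interval as a direct factor. By (H1) and (H2) these pieces have no homology. Hence $\tp Y'\leqslant2\dim V_k-C$.

Stratify $Y'\setminus Y_k(\Pi)$ by the degree $b\geqslant1$ of the base divisor. The fibre over a base divisor $\dv h$ is $Y_{k-b}(h^d\Pi)$, and $h^d\Pi$ has the same polar divisor as $\Pi$. By induction, the stratum has $\tp$ at most
$$
2\dim V_k-2(N-1)b-\min(C,k-b-s)\leqslant2\dim V_k-\min(C,k-s)-1.
$$
The exact sequence of the closed subset $Y'\setminus Y_k(\Pi)$ completes the proof. Q.E.D.\vspace{0.2cm}

{\bf 2.4. Proof of Proposition 2.1.} We assume $E\geqslant(2\beta+3)m$, so that the minimum in Lemma 2.2 equals $C$ whenever we apply it.

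{\it Step 1: the strata.} For $(x,P)\in U_K$ write $x=hy$ with $y\in V^\circ_{E+k}$. Put $\sigma=\sum\nu_t^+[t]$ and $s=\deg\sigma$. Then $P\in\Pol_K(\sigma+d\dv h)$. Multiplication by $h^d$ identifies this space with the space of sections of $\omega_{\PP^1}(-d(E+k))(\sigma)$ over the finite scheme $\sigma+d\dv h$. Let $\Pi$ be the section corresponding to $P$. Its zero divisor is $\sum\nu_t^-[t]$, and $W(x,P)$ depends only on $y$ and the polar part of $\Pi$.

Call $t$ {\it special} if $t\in\{0,\infty\}$ or $\nu_t\notin\{0,-1\}$. Call a special point {\it empty} if $a_t(P)=0$. By (\ref{cons}), the points $0$ and $\infty$ are not empty. Stratify $U_K$ by $k,\nu_0,\nu_\infty$ and the unordered list of the values $\nu_t$ at the other special points, each marked as empty or not. By (\ref{level}), the number of strata is bounded independently of $K$.

These strata come from a filtration by closed subsets. To see this, fix the following invariants in turn; each is semicontinuous once the previous ones are fixed.
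\begin{itemize}
\item The height. Then $[y]$ and $\dv h$ vary continuously.
\item The number $s$. Then $\sigma$ and $\Pi$ vary continuously.
\item The degree of $\Delta=\sum\max(\nu_t^--1,0)[t]$. Then $\Delta$ varies continuously, since zeros of $\Pi$ persist in a limit and a collision of zeros raises $\deg\Delta$.
\item The multiplicities in $\sigma$ and $\Delta$, and the values $\nu_0,\nu_\infty$.
\item The number of empty points with each value of $\nu_t$.
\end{itemize}
The filtration is compatible with $A$ and with stabilization, and $U^\circ_K$ is a union of strata.

Fix a stratum ${\cal Z}$. Let $p_0$ be the number of points of $\sigma$ among $0,\infty$. Let $n_-$ be the number of special points $t\neq0,\infty$ with $\nu_t<0$, and let $\delta$ be the sum of the $\nu_t^-$ over all special points. Put
$$
\kappa=\iota k-\frac{\iota s}{d-1}-p_0-(\delta-n_-).
$$
We have $s\geqslant(d-1)k$ by (\ref{cons}), and $\delta-n_-\geqslant\nu_0^-+\nu_\infty^-$. Therefore
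\begin{equation}\label{kappa}
\kappa\leqslant0,\qquad\mbox{and}\quad\kappa\leqslant-1\ \mbox{ if }\ (\nu_0,\nu_\infty)\neq(0,0).
\end{equation}
In Steps 2 and 3 we show that
\begin{equation}\label{van}
\HH_i({\cal Z})=\HH_i^A({\cal Z})=0\qquad\mbox{for }i>2\kappa.
\end{equation}

{\it Step 2: conditions at the special points.} Let $n_0$ be the number of non-empty special points with $\nu_t\leqslant0$. Let $Y$ be the space of the following data: the tuple $y$, the special points with their markings, the polar part of $\Pi$, and the first non-zero coefficient of $\Pi$ at each of those $n_0$ points. The data are subject to $\re W\leqslant0$ and are taken modulo $(y,\Pi)\sim(uy,u^{-d}\Pi)$, $u\in\C^*$. The space $Y$ does not depend on $K$.

Before we divide by $\C^*$, the data other than $y$ form a variety of dimension $s+(p-p_0)+n_-+n_0$, where $p$ is the number of points of $\sigma$. Dividing by $\C^*$ lowers $\tp$ by $2$. So Lemma 2.2 and (H1) give
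\begin{equation}\label{topY}
\tp Y\leqslant2\bigl(\dim\PP(V_{E+k})-(\beta-1)s-p_0+n_-+n_0\bigr).
\end{equation}

Let ${\cal Z}'_K$ be the space of all pairs $(x,P)$ over points of $Y$ which have the prescribed behaviour at the special points, with no restriction on the other zeros of $\Pi$. It contains ${\cal Z}_K$ as an open subset.

To describe it, write $h=h_0h'$. Here $h_0$ has order $L$ at $0$ and $\infty$, order $\nu_t^-/d$ at the empty points, and order $\lfloor\nu_t^-/d\rfloor+1$ at the remaining special points with $\nu_t<0$. The only condition on $h'$ is that it does not vanish at the empty points. Given $x$, the polar part $P$ ranges over an affine space of dimension
\begin{equation}\label{rank}
d(K-E-k)-\delta-n_0.
\end{equation}

Suppose first that there are no empty points. Then $x$ ranges over a sphere bundle as in Lemma 2.1, with ${\cal L}=\C h_0y$. Add twice (\ref{rank}) to (\ref{topY}) and subtract $\lambda(K)$. Since $\beta-1=\iota/(d-1)$, the result is $2\kappa$. So ${\cal Z}'$ satisfies (\ref{van}).

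If there are empty points, record the non-zero values of $h'$ at them, up to a common positive real factor. For large $K$ this makes the space of tuples $x$ an affine bundle over a space independent of $K$. The transition maps are inclusions of affine subbundles, with the normal bundles of Lemma 2.1(i). So in this case all the groups $\HH_i({\cal Z}')$ and $\HH_i^A({\cal Z}')$ vanish.

{\it Step 3: the other double zeros.} A point of ${\cal Z}'_K$ lies outside ${\cal Z}_K$ exactly when it has a {\it bad point}: a zero of $h$, different from the prescribed special points, at which $\Pi$ vanishes at least twice. Bad points cannot approach special points, because the multiplicity of the zero divisor of $\Pi$ at each special point is constant on ${\cal Z}'_K$. Hence a limit of bad points is bad.

Let ${\cal R}_K$ be the space of pairs consisting of a point of ${\cal Z}'_K$ and a probability measure supported on its bad points. The projection ${\cal R}_K\to{\cal Z}'_K\setminus{\cal Z}_K$ is proper and its fibres are simplices. So it induces isomorphisms on $H_*$ and $H^A_*$.

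Filter ${\cal R}_K$ by the closed subsets where the measure has at most $j$ atoms. The part with exactly $j\geqslant1$ atoms is described as in Step 2, with three changes:
\begin{itemize}
\item $Y$ is replaced by a bundle over it with fibres of real dimension $2j+(j-1)$;
\item $h_0$ acquires simple zeros at the atoms;
\item the dimension (\ref{rank}) drops by $2j$.
\end{itemize}
So its stable homology, ordinary or equivariant, vanishes in degrees above $2\kappa-j-1$.

For a given $K$ the filtration is finite, and stabilization preserves the number of atoms. Therefore the stable homology of ${\cal Z}'\setminus{\cal Z}$ vanishes in degrees above $2\kappa-2$. This proves (\ref{van}). It also shows that $\HH_i({\cal Z}')\cong\HH_i({\cal Z})$ for $i\geqslant2\kappa$.

{\it Step 4: conclusion.} Claim (i) follows from (\ref{kappa}) and (\ref{van}). On $U\setminus U^\circ$ we have $(\nu_0,\nu_\infty)\neq(0,0)$. So $\HH_0(U\setminus U^\circ)=0$, which gives (ii).

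The closed subset ${\cal Z}_0=\Omega^\flat\cap U^\circ$ of $U^\circ$ is the stratum with $k=\nu_0=\nu_\infty=0$ and no other special points. It has $\kappa=0$. The space ${\cal Z}_0'$ is the complement in the vector bundle $\Omega^\flat$ of the two subbundles $\Pi(0)=0$ and $\Pi(\infty)=0$. Their union has $\HH_0=0$, by Lemma 2.1. We get
$$
\HH_0(\Omega^\flat)\hookrightarrow\HH_0({\cal Z}'_0)\cong\HH_0({\cal Z}_0)\hookrightarrow\HH_0(U^\circ),
$$
where the last map is injective because $\HH_1(U^\circ\setminus{\cal Z}_0)=0$. This is (iii). Q.E.D.

\section{Proof of non-ruledness}

Suppose that $X$ is both regular and ruled. Take $e,m,\xi$ from Proposition 1.1, then $\rho=2^r$, $E$, $y_*$ as in Subsection 1.1, and put $L=\rho m$. Let $\Gamma_i\subset G$ be the subgroup of order $2^i$, and $\Gamma=\Gamma_r$. We transfer the relation of Section 1 to $\Omega_K$ (Subsection 3.1), pass to fixed points $r$ times (Subsection 3.2), and reach a contradiction (Subsection 3.3).\vspace{0.2cm}

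{\bf 3.1. The class of a local cycle.} Choose a large $M$ such that $K=E+e+M$ is divisible by $\rho$. Let $\eta\colon V_{E+e}\to S_M$ be a {\it conjugate-linear} map sending the monomial basis vectors to distinct monomials, a vector of degree $j$ going to some $t^{j'}$ with
$$
j'\equiv-j\bmod\rho,\qquad L\leqslant j'\leqslant M-L.
$$
This map is injective and $\Gamma$-equivariant. The unit vector
$$
x^\sharp=\eta(x)x/\|\eta(x)x\|\in V_K
$$
depends only on $[x]$, and it has the same height as $x$.

For a frame $B$, let ${\cal E}$ be the topological complex vector bundle on $B\times\PP(V_{E+e})$ with fibre
$$
\Pol_K(\sigma_b+d\dv\eta(x)).
$$
It is $\Gamma$-equivariant, of rank $|\sigma|+dM$. Over $Z(B)$ we have $W(x^\sharp,P)=0$ and $\sum\nu_t^+\leqslant m$. So $(b,[x],P)\mapsto(x^\sharp,P)$ is a proper $\Gamma$-equivariant map
$$
{\cal E}|_{Z(B)}\to\Omega_K.
$$
For a local cycle $\Phi$, let $\langle\Phi\rangle\in H_{\lambda(K)}(\Omega_K)$ be the push-forward of the fundamental class of ${\cal E}|_\Phi$. It depends only on the homology class of $\Phi$ in $Z(B)$.

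Stabilization amounts to replacing $\eta$ by $t^q\eta$. We always take $q$ divisible by $2\rho$.

{\bf Proposition 3.1.} {\it There is a negligible cycle $\Phi$ with $\langle Q_{de}\rangle=\langle\Phi\rangle$.}

{\bf Proof.} By Proposition 1.1, it is enough to show for $de\leqslant j<m$ that $\langle Q_j\rangle+\langle Q_{j+1}\rangle$ is the class of a negligible cycle.

Take the bundle ${\cal E}$ of the one-point frame with $\sigma=(j+1)[0]$, and restrict it to $Q_j$. Its part where $\re W\leqslant0$ maps properly to $\Omega_K$. Write $x^\sharp=hx$. Multiplication by $h^d$ makes ${\cal E}|_{Q_j}$ an affine bundle over the algebraic variety
$$
\{(x,P')\ |\ [x]\in Q_j,\ P'\in\Pol_{E+e}((j+1)[0])\}/\C^*,
$$
where $\C^*$ acts with weights $1$ and $-d$.

On this variety $W$ is a regular function. It is the product of the coefficient of $t^{-j-1}dt$ in $P'$ and the coefficient of $t^j$ in $F(x)$. Its divisor is homologous to zero in $\{\re W\leqslant0\}$, since it is the Gysin pull-back of the class of the point $0$, and that class vanishes in a closed half-plane.

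The first factor contributes $\langle Q_j\rangle$. The divisor of the second factor on $Q_j$ is $Q_{j+1}$ plus $G$-invariant components that miss $o$. These components are negligible. Q.E.D.

Let $|\Phi|$ be the disjoint union of the components of $\Phi$.\vspace{0.2cm}

{\bf 3.2. Passing to fixed points.} For $0\leqslant i\leqslant r$ let $\Omega_{(i)}\supset U_{(i)}\supset U_{(i)}^\circ$ be the spaces of Section 2 with the parameters $(E,e,m,L,K)$ replaced by
$$
(E/2^i,\ \lfloor e/2^i\rfloor,\ m,\ L/2^i,\ K/2^i).
$$
Let $\lambda_i$ be the corresponding value of $\lambda$. Proposition 2.1 applies to all of these spaces.

{\bf Lemma 3.1.} {\it For $i<r$, the substitution $t'=t^2$ identifies the fixed locus $\Omega_{(i)}^A$ with a closed subset of $\Omega_{(i+1)}$, and}
$$
\Omega_{(i)}^A\cap U_{(i+1)}^\circ\subset U_{(i)}.
$$

{\bf Proof.} At a fixed point, $x=x'(t^2)$ and $P$ is the pull-back of a unique polar part $P'$. We have $\hgt x=2\hgt x'$ and $W(x,P)=2W(x',P')$.

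A pole of $P'$ of order $a$ away from $0,\infty$ gives two poles of $P$ of order $a$. At $0$ or $\infty$ it gives one pole of order $2a-1$, and there $\nu=2\nu'-1$. Hence $\sum\nu'^+\leqslant\sum\nu^+\leqslant m$. So the fixed locus is the subset of $\Omega_{(i+1)}$ given by the closed condition $\sum\nu^+\leqslant m$ on the pull-back.

Since $\theta<1$, we have $\theta(2a-1)>2\lfloor\theta a\rfloor-1$, that is, $\lceil\theta(2a-1)\rceil\geqslant2\lfloor\theta a\rfloor$. Therefore $\ell(P)\geqslant2\ell^\circ(P')$, which gives the inclusion. Q.E.D.

Let ${\cal E}_i={\cal E}^{\Gamma_i}$. This is a vector bundle on each component of the $\Gamma_i$-fixed locus of $B\times\PP(V_{E+e})$. By Lemma 3.1, its restriction to $Z(B)^{\Gamma_i}$ maps properly to $\Omega_{(i)}$. For $i<r$ this map is equivariant for $A=\Gamma_{i+1}/\Gamma_i$.

Call a homology class on $\Omega_{(i)}$ {\it negligible} if it is a sum of push-forwards of classes $[{\cal E}_i|_\Psi]$, where the $\Psi\subset|\Phi|^{\Gamma_i}$ are irreducible, closed and $G$-invariant.

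Let $\zeta_i$ be the push-forward of the fundamental class of ${\cal E}_i$ over
$$
Q_{de}^{\Gamma_i}=\{[t^ey(t^{2^i})]\}\cong\PP(V^\circ_{E/2^i}).
$$
Over this locus $x^\sharp=h(t^{2^i})y(t^{2^i})$, and the fibre of ${\cal E}_i$ is $\Pol_{K/2^i}(d\dv h)$. So its image is the restriction of the vector bundle $\Omega_{(i)}^\flat$ to a section of the sphere bundle. Hence $\zeta_i$ has degree $\lambda_i$ and represents the basic class.

{\bf Proposition 3.2.} {\it Let $0\leqslant i\leqslant r$. After sufficient stabilization, $\zeta_i$ agrees on $U_{(i)}^\circ$ with a negligible class of degree $\lambda_i$.}

{\bf Proof.} For $i=0$ this is Proposition 3.1. Let $i<r$, and suppose that $\zeta_i=\phi_i$ on $U_{(i)}^\circ$, with $\phi_i$ negligible. Both sides are sums of images of fundamental classes of $A$-spaces, so they have natural equivariant lifts. Let $\alpha\in H^A_{\lambda_i}(U_{(i)})$ be the difference of the lifts.

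By Proposition 2.1(ii), the image of $\alpha$ in $\HH_0(U_{(i)})$ is zero. By (\ref{gysin}) and Proposition 2.1(i), its image in $\HH^A_0(U_{(i)})$ is zero too. So after further stabilization $\alpha=0$. From now on $K$ is fixed, and all spaces are finite-dimensional.

The localization theorem of Smith theory says that for an $A$-space $Y$, push-forward gives an isomorphism
$$
H_*(Y^A)\otimes\FF[w^{\pm1}]\longrightarrow H^A_*(Y)[w^{-1}].
$$
Denote its inverse by ${\rm loc}$. It commutes with proper push-forward and with restriction to invariant open subsets. We apply it to both lifts.

The class $\zeta_i$ comes from a manifold with connected fixed locus. The localization of the fundamental class of that manifold is the class of the fixed locus divided by the normal Euler class. So the component of ${\rm loc}\,\zeta_i$ in $H_{\lambda_{i+1}}$ is a class whose image in $\Omega_{(i+1)}$ is $\zeta_{i+1}$.

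We claim that every component of ${\rm loc}\,\phi_i$ maps to a negligible class on $\Omega_{(i+1)}$. Let $\Psi\subset|\Phi|^{\Gamma_i}$ be irreducible and $G$-invariant. Its function field is generated by eigenfunctions of $G$. If $A$ acts non-trivially on $\Psi$, one of these, say $f$, changes sign under $A$. The complex sign representation has Euler class $w^2$, so
$$
w^2[\Psi]=[\dv f],
$$
and the components of $\dv f$ are $G$-invariant. By induction on $\dim\Psi$ we may therefore assume that $A$ fixes $\Psi$ pointwise.

In that case ${\cal E}_i={\cal E}_{i+1}\oplus{\cal N}$ over $\Psi$, where $A$ acts on ${\cal N}$ by $-1$. The localization of $[{\cal E}_i|_\Psi]$ is $[{\cal E}_{i+1}|_\Psi]$ divided by the equivariant Euler class of ${\cal N}$. The bundle ${\cal N}$ is defined on a whole component of the $\Gamma_{i+1}$-fixed locus of $B\times\PP(V_{E+e})$, and this component is a product of projective spaces. So the coefficients of the inverse Euler class are polynomials in hyperplane classes. The intersection of a $G$-invariant subvariety with a hyperplane class is represented by the divisor of a coordinate that is an eigenvector of $G$, which is again a $G$-invariant cycle. This proves the claim.

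Now take the component of degree $\lambda_{i+1}$ in the equality ${\rm loc}\,\alpha=0$, which holds on $U_{(i)}^A$. By Lemma 3.1 we may restrict it to $\Omega_{(i)}^A\cap U_{(i+1)}^\circ$ and push it forward to $U_{(i+1)}^\circ$. The result is the assertion for $i+1$. Q.E.D.\vspace{0.2cm}

{\bf 3.3. The last step.}

{\bf Proposition 3.3.} {\it Every negligible class of degree $\lambda_r$ on $\Omega_{(r)}$ is zero.}

{\bf Proof.} Let $(b,[x])\in Z(B)^\Gamma$. The divisor $\sigma_b$ and the base divisor of $x$ are $\Gamma$-invariant and have degree less than $\rho$. So both are supported on $\{0,\infty\}$. The height of $x$ is divisible by $\rho$, so it equals $E$. Thus
$$
x=t^ay(t^\rho),\qquad y\in V^\circ_{E/\rho},\quad0\leqslant a\leqslant e,
$$
and there are finitely many possibilities for $(b,a)$.

Fix $(b,a)$. Let $\epsilon\in\{0,1,2\}$ be the number of points $t\in\{0,\infty\}$ at which the multiplicity of $\sigma_b$ exceeds $d\ord_tx$. As $m<\rho$, the congruence $F(x)\equiv0\bmod\sigma_b$ says exactly that $F(y)$ vanishes at these $\epsilon$ points. This defines an irreducible subvariety of codimension $\epsilon$ in $\PP(V^\circ_{E/\rho})$. It contains the test point $y=y_*$, which does not lie on $|\Phi|$. So $|\Phi|^\Gamma$ meets it in a set of dimension less than $\dim\PP(V_{E/\rho})-\epsilon$.

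Write $x^\sharp=h(t^\rho)y(t^\rho)$, where $\deg h=(K-E)/\rho$. The divisor $\sigma_b+d\dv\eta(x)$ differs from $d\dv h(t^\rho)$ only at $0$ and $\infty$. The difference is less than $\rho$ in absolute value, and it is positive exactly at the $\epsilon$ points above. An invariant polar part at $0$ or $\infty$ has pole order congruent to $1$ modulo $\rho$. Hence ${\cal E}_r$ has rank $d(K-E)/\rho+\epsilon$ on this locus.

Adding the two dimensions, we see that the total space of ${\cal E}_r$ over $|\Phi|^\Gamma$ has real dimension less than $\lambda_r$. Q.E.D.

Propositions 3.2 and 3.3 show that the basic class in $\HH_0(U_{(r)}^\circ)$ vanishes. This contradicts Proposition 2.1(iii) and proves Theorem 3.

\section{Estimates for the local conditions}

It remains to prove Theorem 4. We check $({\rm R}_1)$ in Subsection 4.1. The conditions with $a\geqslant2$ are checked in Subsection 4.2 for case (i) and in Subsection 4.3 for case (ii).

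In both cases $c\geqslant2\beta+2$. In case (ii) with $X$ smooth, this reads $n(d-1)\geqslant2(n+1)$, which holds for $d\geqslant4$. With $X$ singular it reads $(n-1)(d-1)\geqslant2(n+1)$, which holds for $d\geqslant5$, and for $d=4$, $n\geqslant5$. In particular $c>4$, so $F$ is irreducible.\vspace{0.2cm}

{\bf 4.1. The first condition.}

{\bf Proposition 4.1.} {\it We have $\tp J_1\leqslant2N-c$. Hence $c\geqslant2\beta+2$ implies $({\rm R}_1)$.}

{\bf Proof.} By duality,
$$
H_j(J_1)=H^{2N-j}(\C^N\setminus\{0\},\{\re F>0\}).
$$
The set $\{\re F>0\}$ is homotopy equivalent to the Milnor fibre $\{F=1\}$. By the theorem of Kato and Matsumoto \cite{KM}, the Milnor fibre of a function whose critical locus has codimension $c$ is $(c-2)$-connected. So the relative cohomology vanishes in degrees less than $c$. Q.E.D.\vspace{0.2cm}

{\bf 4.2. Arbitrary singularities.} For $a\geqslant2$ let $C_a$ be the set of jets $y\in(\C[\tau]/\tau^a)^N$ such that
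$$
y(0)\neq0,\qquad\ord\nabla F(y)\geqslant\lfloor a/2\rfloor,\qquad\ord F(y)\geqslant a-1.
$$

{\bf Proposition 4.2.} {\it For $a\geqslant2$ we have $\tp J_a\leqslant2\dim C_a$.}

{\bf Proof.} Fix $y$ modulo $\tau^{\lceil a/2\rceil}$. By Taylor's formula, $F_{a-1}$ is an affine function of the remaining coefficients. It is non-constant unless $\ord\nabla F(y)\geqslant\lfloor a/2\rfloor$. By (H1) and (H2), the part of $J_a$ where this inequality fails has no homology.

Next consider the jets for which the inequality holds and $\ord F(y)=i<a-1$. The group $\C$ acts on them by $y\mapsto\exp(u\tau^{a-1-i})y$. This fixes $F_i\neq0$ and adds $duF_i$ to $F_{a-1}$. So the corresponding part of $J_a$ is the product of a space with a closed half-plane, and it has no homology either. What remains is contained in $C_a$. Q.E.D.

We can now prove Theorem 4(i). We need ${\rm codim}\,C_a\geqslant a\beta+1$ for all $a\geqslant2$. Put $a_0=\lfloor(c-1)/\beta\rfloor$.

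On $C_a$ we have $\nabla F(y(0))=0$, so ${\rm codim}\,C_a\geqslant c$. This suffices for $a\leqslant a_0$.

By Musta\c t\u a's theorem \cite{Mu}, the jets along which an ideal with log canonical threshold $\gamma$ has order at least $k$ form a set of codimension at least $k\gamma$. The ideal $(F)+(\nabla F)^2$ has order at least $a-1$ on $C_a$. So for $a>a_0$
$$
{\rm codim}\,C_a\geqslant(a-1)\gamma\geqslant(a-1)\beta+(\beta+1)=a\beta+1.
$$
This proves Theorem 4(i).\vspace{0.2cm}

{\bf 4.3. Ordinary multiple points.} Let $a\geqslant2$. If $\nabla F(y(0))\neq0$, then $F_{a-1}$ is a non-constant affine function of the last coefficient of $y$, so these jets contribute no homology. It remains to consider jets centred over one singular point of $X$, of multiplicity $\mu\leqslant d-2$. Note that
\begin{equation}\label{mu}
n+1=(d-1)\beta\geqslant\mu\beta+1.
\end{equation}

In suitable coordinates $y=u\cdot(1,z)$, where $u$ is a unit and $z\in(\tau\C[\tau]/\tau^a)^{n+1}$. Then
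$$
F(y)=u^d\bigl(f_\mu(z)+\dots+f_d(z)\bigr),
$$
where $f_j$ is a form of degree $j$, and $\nabla f_\mu$ vanishes only at the origin. By (H1) we may fix $u$.

Suppose that $z=\tau^iz'$ with $z'(0)\neq0$, and that $a-i\mu\geqslant2$. Then $F_{a-1}$ is an affine function of the coefficient of $\tau^{a-i\mu-1}$ in $z'$. Its linear part is $u(0)^d\nabla f_\mu(z'(0))\neq0$. So these jets contribute no homology.

Write $a=q\mu+b$ with $1\leqslant b\leqslant\mu$. If $b\geqslant2$, only the jets with $\ord z\geqslant q+1$ remain. By (\ref{mu}) their codimension is
$$
(q+1)(n+1)\geqslant a\beta+1.
$$

If $b=1$, then $q\geqslant1$ and only the jets $z=\tau^qz'$ remain. On them $F_{a-1}=u(0)^df_\mu(z'(0))$. The Milnor fibre of $f_\mu$ is $(n-1)$-connected. As in Proposition 4.1, it follows that the subset of $\C^{n+1}$ where $\re u(0)^df_\mu\leqslant0$ has $\tp\leqslant n+1$. So the remaining jets have $\tp$ at most
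$$
2\left(aN-q(n+1)-\frac{n+1}{2}\right)\leqslant2(aN-a\beta-1),
$$
by (\ref{mu}) and the inequality $(n+1)/2\geqslant\beta$.

In both cases $({\rm R}_a)$ holds. This proves Theorem 4, and with it Theorems 1 and 2.

\end{document}
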